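\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,bottom=3cm,top=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{cnjintro}[thmintro]{Conjecture}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{claim*}{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\cA}{\mathcal{A}}
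\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Act}{\operatorname{Act}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[Actions of nonamenable groups have maximal complexity]{Actions of nonamenable groups on $\mathcal{Z}$-stable C*-algebras have maximal complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L55, 03E15; Secondary 46L35, 46L40}
\keywords{Nonamenable group, cocycle conjugacy, Jiang--Su algebra, spectral gap, Borel complexity, complete orbit equivalence relation}

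\begin{abstract}
Let $\Lambda$ be a countable nonamenable group, and let $A$ be a nonzero separable nuclear $\JS$-stable C*-algebra. To every compact metrizable space we assign, in a Borel way, a strongly outer action of $\Lambda$ on $A$. Homeomorphic spaces give conjugate actions, and non-homeomorphic spaces give actions that are not even outer conjugate.

It follows that conjugacy, cocycle conjugacy, and weak cocycle conjugacy of strongly outer actions of $\Lambda$ on $A$ are Borel bireducible with the complete orbit equivalence relation. This is the largest complexity that they can have. In particular, they are complete analytic sets, which for strongly self-absorbing $A$ proves a conjecture of Gardella and Lupini. Nuclearity is not needed if $A$ has a nontrivial trace or absorbs $\Oi$.
\end{abstract}

\maketitle

\section{Introduction}

In the best understood cases, the number of outer actions of a countable group on an operator algebra is governed by amenability. The model result concerns the hyperfinite II$_1$ factor $\mathcal R$; see \cite{Ocn,Jon,BV}.

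\begin{theorem*}[Ocneanu, Jones, Brothier--Vaes]
A countable amenable group has exactly one outer action on $\mathcal R$ up to cocycle conjugacy. A countable nonamenable group has uncountably many.
\end{theorem*}

Among C*-algebras, the role of $\mathcal R$ is played by the strongly self-absorbing ones, such as the UHF-algebras of infinite type, the Jiang--Su algebra $\JS$, and the Cuntz algebras $\mathcal O_2$ and $\Oi$. Outerness has to be replaced by strong outerness. The following was conjectured by Gardella and Lupini in \cite{GL1} for stably finite $D$. They restated it in \cite{GL2} for all $D$, without the assertion on complexity. Part~(1) is also due to Szab\'o \cite{Sza}.

\begin{cnjintro}\label{cnj}
Let $D$ be a strongly self-absorbing C*-algebra and let $\Lambda$ be a countable torsion-free group.
\begin{enumerate}
\item For amenable $\Lambda$, the strongly outer actions of $\Lambda$ on $D$ form one cocycle conjugacy class.
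\item For nonamenable $\Lambda$, they form uncountably many classes, and cocycle conjugacy is a complete analytic set.
\end{enumerate}
\end{cnjintro}

Part~(1) was proved by Gabe and Szab\'o \cite{GS} for purely infinite $D$, and in a recent preprint of Gardella \cite{Gar} for stably finite $D$. Part~(2) was proved in \cite{GL1} when $D$ is a UHF-algebra and $\Lambda$ has an infinite subgroup with relative property (T). In \cite{GL2}, it is shown that a group containing $\mathbb F_2$ has uncountably many strongly outer actions on any $\JS$-stable C*-algebra with a tracial state, and that any nonamenable group has at least two on a stably finite $D$. To our knowledge, nothing more was known for a general nonamenable group.

We prove part~(2) for all nonamenable groups, with or without torsion, and we determine the complexity exactly. We call a lower semicontinuous trace \emph{nontrivial} if it takes a value other than $0$ and $\infty$ on some positive element.

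\begin{thmintro}\label{thm:main}
(See Theorem~\ref{thm:reduction} and Corollary~\ref{cor:complete}.) Let $\Lambda$ be a countable nonamenable group and let $A$ be a nonzero separable $\JS$-stable C*-algebra. Assume that $A$ is nuclear, or has a nontrivial lower semicontinuous trace, or is $\Oi$-stable. Then conjugacy, cocycle conjugacy, and weak cocycle conjugacy of strongly outer actions of $\Lambda$ on $A$ are Borel bireducible with the complete orbit equivalence relation. In particular, each has continuum many classes, is a complete analytic set, and is not classifiable by countable structures.
\end{thmintro}

Thus every classification problem given by a Borel action of a Polish group can be translated into the cocycle conjugacy problem for $\Lambda$-actions on, say, the CAR algebra. This goes beyond \cite{GL1} even for property (T) groups, since the actions constructed there are classified by countable abelian groups. Strongly self-absorbing C*-algebras are nuclear and $\JS$-stable \cite{Win}. Combining Theorem~\ref{thm:main} with \cite{GS,Gar}, which are used nowhere else in this paper, we obtain the following dichotomy.

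\begin{corintro}
Let $D$ be a strongly self-absorbing C*-algebra and let $\Lambda$ be a countable torsion-free group. Cocycle conjugacy of strongly outer actions of $\Lambda$ on $D$ has a single class if $\Lambda$ is amenable, and it is a complete orbit equivalence relation otherwise.
\end{corintro}

Two things are left open. We do not treat non-nuclear $\JS$-stable algebras that have no nontrivial trace and do not absorb $\Oi$. We also obtain nothing new about actions on $\mathcal R$. Indeed, in contrast with \cite{GL1}, our actions on $\JS$ and on UHF-algebras all become conjugate in the weak closure; see Remark~\ref{rem:closure}.

The proof reduces homeomorphism of compact metrizable spaces, which is a complete orbit equivalence relation by a theorem of Zielinski \cite{Zie}. In Section~\ref{sec:model} we encode such a space $X$ in a C*-algebra $P_X$, so that $X$ can be read off from any nonempty open subset of $\Prim(P_X)$. In Section~\ref{sec:JS} we glue $P_X$ to a Bernoulli shift, obtaining a simple algebra with fixed point algebra $P_X\otimes\JS$. Fixed point algebras are not preserved by cocycle perturbations. However, spectral gap makes the fixed point algebra a corner of the C*-algebra generated by the Koopman representation. After restricting to the commutator subgroup of $\Lambda$, we show that this larger C*-algebra is an invariant for our actions. Section~\ref{sec:Oinf} treats $\Oi$-stable algebras, with Fock representations in place of the Koopman representation. Section~\ref{sec:borel} completes the proof.

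Several ingredients come from earlier work. The von Neumann algebraic step, Proposition~\ref{prop:rigid}, uses Popa's malleability and spectral gap methods \cite{Po1,Po2,Po3}. We follow Brothier and Vaes \cite{BV} in using a mixing automorphism to control the relative commutant of the fixed point algebra, and in the way intertwiners are composed. Cutting down a Bernoulli shift by a commuting compact group is also the starting point of \cite{GL1}. We control K-theory with the minimal systems of Deeley, Putnam and Strung \cite{DPS}. Measure-preserving extensions of homeomorphisms were used for a related purpose in \cite{HV}. Section~\ref{sec:Oinf} builds on Kumjian's algebras \cite{Kum}; see \cite{OS} for other actions obtained from Pimsner algebras.

Throughout, $\Lambda$ is a countable nonamenable group. Its commutator subgroup $\Lambda'$ is then nonamenable too. Tensor products of C*-algebras are minimal, ideals are closed and two-sided, and $\cM(A)$ is the multiplier algebra of $A$. A trace is a tracial state unless we say otherwise. If $B$ has a distinguished trace, we denote it by $\tau$ and write $\overline B$ for the weak closure of $B$ in its GNS representation.

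\section{Preliminary notions on group actions}

\subsection{Actions of groups on C*-algebras}

Two actions $\alpha$ and $\alpha'$ of $\Lambda$, on C*-algebras $A$ and $A'$, are \emph{outer conjugate} if there are an isomorphism $\psi\colon A\to A'$ and unitaries $u_g\in\cM(A)$ with
\[
\psi^{-1}\circ\alpha'_g\circ\psi=\Ad(u_g)\circ\alpha_g\qquad(g\in\Lambda).
\]
They are \emph{cocycle conjugate} if $u$ can be chosen to be a cocycle, that is, $u_g\alpha_g(u_h)=u_{gh}$. They are \emph{weakly cocycle conjugate} if this identity can be achieved up to scalars, and \emph{conjugate} if one can take $u=1$. An action $\alpha$ is \emph{strongly outer} if, for every $g\neq1$, the automorphism $\alpha_g$ is outer and so is its extension to the weak closure with respect to any $\alpha_g$-invariant trace.

We will use two standard facts \cite[Section IV.3.4]{Bla}. Let $B$ and $A$ be separable, with $B$ nuclear. Then $\Prim(B\otimes A)=\Prim(B)\times\Prim(A)$. If $B$ is also simple, then every ideal of $B\otimes A$ has the form $B\otimes I$.

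\subsection{Spectral gap and intertwining}

\begin{lemma}\label{lem:gap}
There are a finite set $S\subseteq\Lambda'$ and $\delta>0$ with the following property. Let $\cH=\bigoplus_\Sigma\cH_\Sigma$ be a Hilbert space, where $\Sigma$ runs over the finite subsets of $\Lambda$. Let $V_g$, for $g\in S$, be unitaries with $V_g\cH_\Sigma=\cH_{g\Sigma}$. Then
\[
\delta\|\xi\|\leq\max_{g\in S}\|V_g\xi-\xi\|\qquad\text{for all }\xi\perp\cH_\emptyset.
\]
If every $V_g$ is the identity on $\cH_\emptyset$, then the projection onto $\cH_\emptyset$ belongs to $C^*(V_g:g\in S)$.
\end{lemma}

\begin{proof}
The nonamenable group $\Lambda'$ acts freely on $\Lambda$. Hence there are $S$ and $\delta$ with $\max_{g\in S}\|g\nu-\nu\|_1\geq2\delta$ for all probability measures $\nu$ on $\Lambda$. For a unit vector $\xi\perp\cH_\emptyset$, set $\nu_\xi=\sum_\Sigma\|\xi_\Sigma\|^2|\Sigma|^{-1}1_\Sigma$. Then $\nu_{V_g\xi}=g\nu_\xi$ and $\|\nu_\xi-\nu_\eta\|_1\leq2\|\xi-\eta\|$, which gives the inequality. The projection in the last assertion is the spectral projection of $\sum_{g\in S}(1-V_g)^*(1-V_g)$ at the isolated point $0$.
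\end{proof}

\begin{theorem}[{Popa \cite[Section 2]{Po2}}]\label{thm:popa}
Let $M$ be a II$_1$ factor with separable predual. Let $\cF\subseteq M$ and $Q\subseteq zMz$ be von Neumann subalgebras, where $z$ is a nonzero projection. Then one of the following holds.
\begin{enumerate}
\item There are unitaries $b_j\in Q$ with $\|E_\cF(xb_jy)\|_2\to0$ for all $x,y\in M$.
\item There are $n\in\N$, a projection $p\in M_n(\cF)$, a normal unital homomorphism $\varphi\colon Q\to pM_n(\cF)p$, and a nonzero $v\in zM_{1,n}(M)p$ with $bv=v\varphi(b)$ for all $b\in Q$.
\end{enumerate}
\end{theorem}

\subsection{Traceable representations}

We call a factor representation $\pi$ of a separable C*-algebra $A$ \emph{traceable} if $\pi(A)$ contains a nonzero positive element whose support projection is finite in $\pi(A)''$.

\begin{lemma}\label{lem:traceable}
Let $A$ be a separable C*-algebra.
\begin{enumerate}
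\item If $A$ has a nontrivial lower semicontinuous trace, then it has a traceable factor representation.
\item Let $B$ be simple, separable, unital and nuclear with a unique trace, and let $\pi$ be a traceable factor representation of $B\otimes A$. Then $R=\pi(1\otimes A)''$ is a semifinite factor, $\pi(B\otimes A)=B\otimes\pi(1\otimes A)$, and $\pi(B\otimes A)''=\overline B\ovt R$. If $A$ is $\JS$-stable, then $R$ is of type II.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Let $t$ be the trace, and choose $a\geq0$ with $0<t(a)<\infty$. For small $\varepsilon$, the restriction of $t$ to the hereditary subalgebra $A_0$ generated by $b=(a-\varepsilon)_+$ is bounded and nonzero. By the Krein--Milman theorem, $A_0$ has an extreme trace, so $A_0^{**}$ has a finite factor as a direct summand. The central cover of this summand in $A^{**}$ defines a factor representation in which $b$ has nonzero finite support.

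(2): Put $M=\pi(B\otimes A)''$, with its semifinite trace $\Tr$. The center of $R$ is central in $M$, so $R$ is a factor. Let $J\subseteq M$ be the norm closed ideal generated by the finite projections. Both $\ker\pi$ and the strictly larger ideal $\pi^{-1}(J)$ have the form $B\otimes I$. This gives the description of $\pi(B\otimes A)$, as well as $a\geq0$ with $0\neq\pi(1\otimes a)\in J$. For small $\varepsilon$, the support $f\in R$ of $\pi(1\otimes(a-\varepsilon)_+)$ is nonzero and finite. Uniqueness of the trace of $B$ gives $\Tr(\pi(b\otimes 1)x)=\tau(b)\Tr(x)$ for $b\in B$ and $x\in fRf$. Hence $fMf=\overline B\ovt fRf$, and so $M=\overline B\ovt R$. The restriction of $\pi$ to $A$ is traceable, and the last assertion follows by applying the above to $A\cong\JS\otimes A$.
\end{proof}

\subsection{Point-like C*-algebras}

We call a separable unital C*-algebra $B$ \emph{point-like} if it is nuclear and the unital map $\C\to B$ is a KK-equivalence. The following known results will be used.

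\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \cite{SWW,TWW} If $B$ is simple and point-like with a unique trace, then $B\otimes\JS\cong\JS$.
\item (Kirchberg, Phillips \cite{Phi}) If $B$ is simple, purely infinite and point-like, then $B\cong\Oi$.
\item \cite[Theorem 5.2]{Ror} A separable nuclear $\JS$-stable C*-algebra with no nontrivial lower semicontinuous trace is $\Oi$-stable. (Quasitraces can be replaced by traces here by exactness; see \cite[Remark 2.29]{BK}.)
\item \cite{DPS} There are an infinite compact metrizable space $\Omega$, with $C(\Omega)$ point-like, and a minimal uniquely ergodic homeomorphism $T$ of $\Omega$, with the following property. Let $w\in C(\Omega)\rtimes_T\Z$ be the canonical unitary and let $\omega_0\in\Omega$. Then $G=C^*(C(\Omega),wC_0(\Omega\setminus\{\omega_0\}))$ is isomorphic to $\JS$.
\end{enumerate}
\end{theorem}

We fix $\Omega$, $T$, $\omega_0$ and $G$ as in (4). The invariant measure $\mu$ is atomless and has full support. The dual action restricts to a circle action $\gamma$ on $G$. As $\mu$ is atomless, $\overline G$ contains the unitary $w$, and $\gamma_z(w)=zw$.

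\subsection{Twisted tensor products}

For a circle action $\gamma$ on a C*-algebra $H$, write $H_k=\{h:\gamma_z(h)=z^kh\text{ for all }z\in\T\}$ for the elements of degree $k$. The following construction is a special case of \cite{MRW}.

\begin{definition}
Let $B$ be a unital C*-algebra with an automorphism $\theta$, and let $H$ be a unital C*-algebra with a circle action $\gamma$. Let $\mathsf u\in B\rtimes_\theta\Z$ be the canonical unitary. We write $B\boxtimes H$ for the closed span in $(B\rtimes_\theta\Z)\otimes H$ of the elements $b\mathsf u^k\otimes h$, with $b\in B$, $k\in\Z$ and $h\in H_k$.
\end{definition}

This is a C*-algebra. It contains $B$, and it contains $H$ via $h\mapsto\mathsf u^k\otimes h$ for $h\in H_k$. For such $h$ we have $hb=\theta^k(b)h$.

\begin{lemma}\label{lem:KK}
If $B$ and $H$ are point-like, then so is $B\boxtimes H$.
\end{lemma}

\begin{proof}
The algebra $B\boxtimes H$ is the fixed point algebra of the circle action $\widehat\theta^{-1}\otimes\gamma$. Since $\mathsf u^*\otimes1$ is a unitary of degree one for this action, $B\boxtimes H$ is a full corner of
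\[
((B\rtimes\Z)\otimes H)\rtimes\T\cong(B\otimes(H\rtimes\T))\rtimes\Z .
\]
In particular it is nuclear. These identifications are natural with respect to $\C\to B$. The $\Z$-equivariant map $H\rtimes\T\to B\otimes(H\rtimes\T)$ is a KK-equivalence. By the Pimsner--Voiculescu sequence in KK-theory and the five lemma, so is the induced map of crossed products by $\Z$. Hence $H=\C\boxtimes H\to B\boxtimes H$ is a KK-equivalence.
\end{proof}

\section{Model algebras for compact metrizable spaces}\label{sec:model}

\subsection{A contractible algebra}

Let $K=(\mathbb R/\Z)^\N\times(\mathbb R/\Z)^\N$, with its Haar measure. Let $\cX$ be the space of nonempty closed subsets of the Hilbert cube $[0,\frac12]^\N\times\{0\}\subseteq K$, with the Vietoris topology. Every nonempty compact metrizable space is homeomorphic to a member of $\cX$.

Binary expansions give a continuous surjection $q\colon\{0,1\}^\N\to K$ that carries the fair coin measure to Haar measure. Through $q$, we regard $C(K)$ as a subalgebra of the diagonal of $M_{2^\infty}$. The next lemma combines arguments of Klee \cite{Kle} and Lax \cite{Lax}.

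\begin{lemma}\label{lem:klee}
If $X,Y\in\cX$ are homeomorphic, then there are a homeomorphism $\phi$ of $K$ with $\phi(X)=Y$ and unitaries $v_k\in M_{2^\infty}$ such that $v_kfv_k^*\to f\circ\phi^{-1}$ for all $f\in C(K)$.
\end{lemma}

\begin{proof}
By Tietze's theorem, a homeomorphism $X\to Y$ and its inverse extend to continuous maps $a,b\colon(\mathbb R/\Z)^\N\to[0,\frac12]^\N$. Let $\phi$ be the result of applying, in this order,
\[
(x,y)\mapsto(x,y+a(x)),\qquad(x,y)\mapsto(x-b(y),y),\qquad(x,y)\mapsto(y,x).
\]
Then $\phi$ preserves Haar measure and $\phi(X)=Y$.

The images $q(c)$ of the cylinders $c$ of length $k$ cover $K$, have measure $2^{-k}$, and overlap in null sets. So any $j$ of the sets $\phi(q(c))$ meet at least $j$ of the sets $q(c')$. By Hall's marriage theorem, there is a permutation $s$ of these cylinders with $\phi(q(c))\cap q(s(c))\neq\emptyset$ for all $c$. The diameters of the sets $q(c)$ tend to zero uniformly as $k\to\infty$. Hence the permutation matrices $v_k\in M_{2^k}$ of these permutations are as required.
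\end{proof}

Set
\[
S_*=\{f\in C([0,1],M_{2^\infty}\otimes M_4):f(0)\in\C1\}.
\]
This algebra embeds unitally in the dimension drop algebra $Z_{2^\infty,3^\infty}$, and hence in $\JS$ by \cite[Proposition 2.2]{Ror}. Fix a unital embedding $\iota\colon S_*\to\JS$. For $s\in[0,1]$, define an endomorphism $r_s$ of $S_*$ by $r_s(f)(t)=f(st)$.

\begin{definition}
For $X\in\cX$, let $S_X\subseteq S_*$ consist of those $f\in C([0,1]\times K,M_4)$ such that $f(0,\cdot)$ is a constant scalar, $f(t,x)\in M_2\oplus M_2$ whenever $x\in X$, and $f(t,x)$ is diagonal whenever $x\in X$ and $t\leq\frac12$.
\end{definition}

\begin{lemma}\label{lem:SX}
Let $X,Y\in\cX$.
\begin{enumerate}
\item $S_X$ is point-like.
\item If $\Prim(S_X)$ and $\Prim(S_Y)$ are homeomorphic, then so are $X$ and $Y$.
\item If $X$ and $Y$ are homeomorphic, there are unitaries $y_k\in S_*$ with $y_k(0)=1$ such that $\Ad(y_k)$ converges pointwise on $S_X$ to an isomorphism $S_X\to S_Y$.
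\end{enumerate}
\end{lemma}

\begin{proof}
(1): The algebra $S_X$ is subhomogeneous. The maps $r_s$ preserve it and contract it onto $\C$.

(2): Since $X$ is nowhere dense in $K$, the center of $S_X$ consists of the continuous functions on the cone over $K$. By the Dauns--Hofmann theorem, the map from $\Prim(S_X)$ onto this cone is determined by the topology of $\Prim(S_X)$. Its fibers have four points over $(0,\frac12]\times X$, two points over $(\frac12,1]\times X$, and one point elsewhere. The first of these sets meets the closure of the second exactly in $\{\frac12\}\times X$.

(3): Take $\phi$ and $v_k$ from Lemma~\ref{lem:klee}. Choose a unitary $y_k\in S_*$ with $y_k(0)=1$ and $y_k(t)=v_k\otimes1$ for $t\geq1/k$. For $f\in S_X$, the value $f(0)$ is scalar, so $y_kfy_k^*$ converges uniformly to the function $(t,x)\mapsto f(t,\phi^{-1}(x))$.
\end{proof}

\subsection{Model algebra}

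We now insert $S_X$ along one orbit of $T$. Let $\Omega_0$ be the complement of the orbit of $\omega_0$. It is conull, hence dense. Choose distinct points $\omega_k\in\Omega_0$, for $k\geq1$, converging to $\omega_0$. Choose $\chi_k\in C(\Omega,[0,1])$ with $\chi_k(\omega_k)=1$, whose supports are pairwise disjoint, avoid $\omega_0$, and shrink to $\omega_0$. Put $\chi=\sum_k\chi_k$, and define a unital homomorphism
\[
\Psi\colon S_*\to C_b(\Omega\setminus\{\omega_0\},\JS),\qquad\Psi(f)(\omega)=\iota(r_{\chi(\omega)}(f)).
\]
Note that $\Psi(f)(\omega_k)=\iota(f)$. Set $L_X=C_0(\Omega\setminus\{\omega_0\},\JS)+\Psi(S_X)$. This C*-algebra contains $C(\Omega)$.

Let $\mathrm{sh}$ be the shift on $\JS^{\otimes\Z}$. Define an automorphism of $C_b(\Omega_0,\JS^{\otimes\Z})$ by $\theta(p)(\omega)=\mathrm{sh}(p(T^{-1}\omega))$. We regard $L_X$ as a subalgebra of $C_b(\Omega_0,\JS^{\otimes\Z})$ through the zeroth tensor factor.

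\begin{definition}
Let $P_X$ be the C*-algebra generated by $\theta^n(L_X)$, for $n\in\Z$. Let $P_*$ be the algebra obtained in the same way from $S_*$.
\end{definition}

All these algebras act faithfully on the Hilbert space $\cH_\Omega=L^2(\Omega,\mu)\otimes L^2(\JS^{\otimes\Z},\tau)$.

\begin{theorem}\label{thm:PX}
Let $X,Y\in\cX$.
\begin{enumerate}
\item $P_X$ is point-like.
\item $P_X$ has no nontrivial $\theta$-invariant ideals. It has a unique $\theta$-invariant trace, which is faithful.
\item If $X$ and $Y$ are homeomorphic, there is an isomorphism $P_X\to P_Y$ that commutes with $\theta$ and is implemented by a unitary on $\cH_\Omega$.
\item If some nonempty open subset of $\Prim(P_X)$ is homeomorphic to an open subset of $\Prim(P_Y)$, then $X$ and $Y$ are homeomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
The algebra $C(\Omega)$ is central in $P_X$. The norm of $p\in P_X$ in the fiber at $\omega$ is $\limsup_{\omega'\to\omega}\|p(\omega')\|$. The fiber at a point of $\Omega_0$ is therefore $\JS^{\otimes\Z}$. The fiber at $\omega_0$ is generated by commuting copies of $S_X$ and of the simple nuclear algebra $\JS^{\otimes(\Z\setminus\{0\})}$, so it is their tensor product. Its norm is given by
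\begin{equation}\label{eq:fiber}
\lim_k\|p(\omega_k)\|.
\end{equation}
Indeed, evaluation along any subsequence of $(\omega_k)$ defines a homomorphism from this fiber into $\ell^\infty(\JS^{\otimes\Z})/c_0(\JS^{\otimes\Z})$ which is injective on $S_X$, and hence injective. The fibers over the rest of the orbit of $\omega_0$ are obtained by applying $\theta$.

Let $P_{X,n}$ be generated by $\theta^j(L_X)$ for $|j|\leq n$, and put $O_n=\{T^j\omega_0:|j|\leq n\}$. The same computation of fibers gives an extension
\begin{equation}\label{eq:ext}
0\to C_0(\Omega\setminus O_n)\otimes\JS^{\otimes(2n+1)}\to P_{X,n}\to\bigoplus_{O_n}S_X\otimes\JS^{\otimes2n}\to0 .
\end{equation}
The ideal is essential, since the elements of $P_{X,n}$ are functions on $\Omega_0$.

(1): By \eqref{eq:ext} and Lemma~\ref{lem:SX}, $P_{X,n}$ is nuclear and satisfies the UCT. Compare \eqref{eq:ext} with $0\to C_0(\Omega\setminus O_n)\to C(\Omega)\to C(O_n)\to0$. The five lemma shows that $C(\Omega)\to P_{X,n}$ is an isomorphism on K-theory. These properties pass to the direct limit $P_X$, and $C(\Omega)$ is point-like.

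(2): A nonzero ideal of $P_X$ meets some $P_{X,n}$, and hence the ideal in \eqref{eq:ext}. As $\JS$ is simple, we conclude that
\begin{equation}\label{eq:ideals}
\text{every nonzero ideal of }P_X\text{ contains a nonzero element of }C(\Omega).
\end{equation}
If the ideal is $\theta$-invariant, then it contains $1$ by minimality of $T$.

The formula $p\mapsto\int\tau(p(\omega))\,d\mu(\omega)$ defines a faithful $\theta$-invariant trace. Any $\theta$-invariant trace restricts to $\mu$ on $C(\Omega)$. Since $\mu(O_n)=0$, its restriction to $P_{X,n}$ is determined by its restriction to the ideal in \eqref{eq:ext}. There it equals $\mu\otimes\tau$.

(3): Let $y_k$ be as in Lemma~\ref{lem:SX}, and let $\lambda\colon S_X\to S_Y$ be the limit of $\Ad(y_k)$. Define $U\colon\Omega\setminus\{\omega_0\}\to\JS$ to be $\Psi(y_k)$ on the support of $\chi_k$, and $1$ outside these supports. It is a continuous unitary function, because $\Psi(y_k)(\omega)=1$ when $\chi(\omega)=0$.

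For $f\in S_X$, the function $U\Psi(f)U^*-\Psi(\lambda(f))$ has norm at most $\|y_kfy_k^*-\lambda(f)\|$ on the support of $\chi_k$, and it vanishes outside these supports. It therefore lies in $C_0(\Omega\setminus\{\omega_0\},\JS)$, and so $UL_XU^*=L_Y$. The formula
\[
\Phi(p)(\omega)=\Big(\bigotimes_{n\in\Z}\Ad U(T^{-n}\omega)\Big)(p(\omega))
\]
defines an automorphism of $C_b(\Omega_0,\JS^{\otimes\Z})$ that commutes with $\theta$ and maps $L_X$ onto $L_Y$. It preserves the trace in each fiber, so it is implemented by a decomposable unitary on $\cH_\Omega$.

(4): Consider the continuous map $\Prim(P_X)\to\Omega$. Its fibers over $\Omega_0$ are single points. The other fibers, which we call special, are homeomorphic to $\Prim(S_X)$. By \eqref{eq:fiber}, the kernels of the evaluations at $\omega_k$ converge to every point of the fiber over $\omega_0$. Hence two points lie in the same fiber exactly when they do not have disjoint neighborhoods. This condition is unchanged on passing to an open subset. By \eqref{eq:ideals}, every nonempty open set contains a nonempty open union of fibers, and such a union contains a special fiber.

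Let $h\colon V\to W$ be a homeomorphism between nonempty open subsets of $\Prim(P_X)$ and $\Prim(P_Y)$. After shrinking both sets, we may assume that $V$ is a union of fibers. Choose a special fiber contained in $W$. Its preimage under $h$ is a whole fiber with more than one point. Thus $\Prim(S_X)\cong\Prim(S_Y)$, and Lemma~\ref{lem:SX} applies.
\end{proof}

\subsection{Recovering the space from a corner}

\begin{definition}\label{df:type}
Let $\cA\subseteq C$ be a nondegenerate inclusion of separable C*-algebras, and let $X\in\cX$. A projection $e\in\cM(C)$ has \emph{type $X$} if there are a decomposition $\cA=B\otimes A_0$, with $B$ simple, unital and nuclear, and a unital subalgebra $F\subseteq B$ isomorphic to $P_X$ or $P_X\otimes\JS$, such that:
\begin{enumerate}
\item $e$ commutes with $F\otimes A_0$, and $f\mapsto fe$ is an isomorphism $F\otimes A_0\to eCe$;
\item $\cA e$ is dense in $Ce$.
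\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:corner}
Let $e_1,e_2\in\cM(C)$ have types $X_1$ and $X_2$, possibly for different decompositions of $\cA$. If $e_1Ce_2\neq0$, then $X_1$ and $X_2$ are homeomorphic.
\end{proposition}

\begin{proof}
Let $e$ have type $X$. The open set $V_e=\{\fp\in\Prim(C):eCe\not\subseteq\fp\}$ is homeomorphic to
\[
\Prim(eCe)=\Prim(P_X)\times\Prim(A_0).
\]
Let $\fp\in V_e$ have second coordinate $\fq$. For $a\in A_0$, this means that $(1\otimes a)e\in\fp$ if and only if $a\in\fq$.

We show that $\fp\cap\cA=B\otimes\fq$. The left side is $B\otimes I$ for some ideal $I$, and clearly $I\subseteq\fq$. Conversely, $(B\otimes\fq)e\subseteq\fp$, so $(B\otimes\fq)Ce\subseteq\fp$ by condition~(2). Since $\fp$ is prime and does not contain $eCe$, we get $B\otimes\fq\subseteq\fp$.

Choose $\fp_0\in\Prim(C)$ not containing $e_1Ce_2$. Then $\fp_0\in V_{e_1}\cap V_{e_2}$. Put $W=\{\fp\in\Prim(C):\fp\cap\cA=\fp_0\cap\cA\}$. By the above, $W\cap V_{e_i}$ is homeomorphic to $\Prim(P_{X_i})$. The set $W\cap V_{e_1}\cap V_{e_2}$ is nonempty and open in both of these spaces. Now apply Theorem~\ref{thm:PX}(4).
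\end{proof}

\section{Actions on algebras with a trace}\label{sec:JS}

\subsection{Construction of the actions}

Let $N=(G^{\otimes\Z})^{\otimes\Lambda}\cong\JS$. It carries three commuting actions: the Bernoulli shift $\beta$ of $\Lambda$, the shift $\sigma$ in the $\Z$-coordinate, and the diagonal circle action $\rho=\gamma^{\otimes(\Lambda\times\Z)}$. Form $N\boxtimes G$ using $\sigma$ and $\gamma$. The actions $\beta$ and $\rho$ extend to it, acting trivially on the new copy of $G$. Using $\theta$ and $\rho$, set
\[
B_X=P_X\boxtimes(N\boxtimes G)\subseteq(P_X\rtimes_\theta\Z)\otimes(N\rtimes_\sigma\Z)\otimes G .
\]
The copies of $P_X$ and $G$ generate $F=P_X\otimes G$. The products $nf$, with $n\in N$ and $f\in F$, span a dense subspace of $B_X$, and
\begin{equation}\label{eq:rel}
np=\theta^k(p)n\quad(n\in N_k,\ p\in P_X),\qquad an=\sigma^l(n)a\quad(a\in G_l,\ n\in N).
\end{equation}
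The product of the canonical traces restricts to a faithful trace $\tau$ on $B_X$. The conditional expectation $N\rtimes\Z\to C^*(\Z)$ given by the trace of $N$ induces a conditional expectation
\[
E\colon B_X\to F,\qquad E(nf)=\tau(n)f.
\]
It preserves $\tau$, so it is faithful.

\begin{definition}
We let $\alpha^X$ be the action of $\Lambda$ on $B_X$ given by $\alpha^X_g(nf)=\beta_g(n)f$.
\end{definition}

By Theorem~\ref{thm:PX}(3), the conjugacy class of $\alpha^X$ depends only on the homeomorphism type of $X$.

\begin{proposition}\label{prop:BX}
The algebra $B_X$ is simple and point-like, with a unique trace. Hence $B_X\otimes\JS\cong\JS$.
\end{proposition}

\begin{proof}
It is point-like by two applications of Lemma~\ref{lem:KK}. Call a state $\varphi$ on $B_X$ \emph{$N$-central} if $\varphi(nb)=\varphi(bn)$ for all $n\in N$ and $b\in B_X$.

\begin{claim*}
If $\varphi$ is $N$-central, then $\varphi=\varphi\circ E$, and $\varphi|_F$ is invariant under $\theta\otimes\id$.
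\end{claim*}

\begin{proof}[Proof of claim]
We have $\varphi|_N=\tau$. Fix $p\in P_X$ and $a\in G_l$. By the Cauchy--Schwarz inequality, there is $x\in L^2(N)$ with $\varphi(npa)=\tau(nx)$ for all $n\in N$. For $m\in N_0$, the relations \eqref{eq:rel} give
\[
\varphi(mnpa)=\varphi(npam)=\varphi(n\sigma^l(m)pa).
\]
Thus $xm=\sigma^l(m)x$ for all $m\in N_0$, and therefore for all $\rho$-invariant $m\in\overline N$. For $h\in\Lambda$, let $w_h\in\overline N$ be the copy of $w$ in position $(h,0)$. Then $\|xw_h-w_hx\|_2\to0$ as $h\to\infty$.

Suppose that $l\neq0$. Take $m=w_hw_{h'}^*$, with $h\neq h'$ both tending to infinity. Then $\|x-m^*\sigma^l(m)x\|_2\to0$, while $m^*\sigma^l(m)\to0$ weakly. So $x=0$. Suppose that $l=0$. For $n\in N_k$, the vector $x$ commutes with $nw_h^{-k}$, and letting $h\to\infty$ shows that it commutes with $n$. So $x$ is a scalar. In both cases $\varphi(npa)=\tau(n)\varphi(pa)$, which proves that $\varphi=\varphi\circ E$.

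If $l\neq0$, we have seen that $\varphi(pa)=0=\varphi(\theta(p)a)$. If $l=0$, choose a nonzero $n\in N_1$. Then
\[
\tau(n^*n)\varphi(pa)=\varphi(npan^*)=\varphi(nn^*\theta(p)a)=\tau(nn^*)\varphi(\theta(p)a).\qedhere
\]
\end{proof}

Every trace on $B_X$ is $N$-central. Since $G$ has a unique trace, the claim and Theorem~\ref{thm:PX}(2) show that it equals $\tau$.

Let $I$ be a proper ideal of $B_X$, and represent $B_X/I$ faithfully and unitally on a Hilbert space. This representation is faithful on the simple algebra $N$. As $N$ is nuclear, its trace is amenable, so it extends to an $N$-central state on the bounded operators \cite[Sections 6.2 and 6.3]{BO}. We obtain an $N$-central state $\varphi$ on $B_X$ that vanishes on $I$. The closure of $E(I)$ is an ideal of $F$ contained in $\ker\varphi$. The largest ideal of $F$ contained in $\ker\varphi$ is proper and $(\theta\otimes\id)$-invariant, so it is zero by Theorem~\ref{thm:PX}(2). Thus $E(I)=0$, and $I=0$. The last assertion follows from Theorem~\ref{thm:known}(1).
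\end{proof}

\begin{remark}\label{rem:closure}
By \eqref{eq:ext}, the weak closure of $P_X$ is $L^\infty(\Omega,\mu)\ovt\overline{\JS^{\otimes\Z}}$ for every $X$. So the extension of $\alpha^X$ to $\overline{B_X}$ does not depend on $X$.
\end{remark}

\subsection{Rigidity in the weak closure}

Fix $X\in\cX$ and a finite factor $R$ with separable predual. Put $M=\overline{B_X}\ovt R$ and $\cF=\overline F\ovt R$, and let $\alpha$ be the action $\alpha^X\otimes\id_R$ on $M$. The map $n\otimes f\mapsto nf$ identifies $L^2(N)\otimes L^2(\cF)$ with $L^2(M)$.

For a finite set $\Sigma\subseteq\Lambda$, let $N^\circ_\Sigma\subseteq N$ be the span of the tensors $\bigotimes_{h\in\Sigma}n_h$, where $n_h$ is an element of trace zero in the $h$-th copy of $G^{\otimes\Z}$. Let $\cH_\Sigma$ be the closed span of $N^\circ_\Sigma\cF$. Then
\begin{equation}\label{eq:decomp}
L^2(M)=\bigoplus_\Sigma\cH_\Sigma,\qquad\cH_\emptyset=L^2(\cF),\qquad\alpha_g(\cH_\Sigma)=\cH_{g\Sigma}.
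\end{equation}
By \eqref{eq:rel}, each $\cH_\Sigma$ is an $\cF$-bimodule.

\begin{lemma}\label{lem:commutant}
We have $M^\alpha=\cF$ and $\cF'\cap M\subseteq\cF$. Moreover, $\alpha_g$ is outer for $g\neq1$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:decomp}. Conjugation by $w\in\overline G\subseteq\cF$ acts on $L^2(N)\otimes L^2(\cF)$ as $\sigma\otimes\Ad(w)$. The matrix coefficients of the powers of $\sigma$ on $L^2(N)\ominus\C$ tend to zero, so everything that commutes with $w$ lies in $\cF$. A unitary implementing $\alpha_g$ commutes with $\cF$, and thus lies in $\cF$. Conjugation by it then preserves every $\cH_\Sigma$, which forces $g=1$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $u_g\in M$ be unitaries such that $\alpha'_g=\Ad(u_g)\circ\alpha_g$ defines an action of $\Lambda$. Assume that its fixed point algebra $Q$ satisfies $Q'\cap M\subseteq Q$.
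\begin{enumerate}
\item After multiplying the $u_g$ by scalars, $u$ is a cocycle for $\alpha$.
\item If $u$ is a cocycle, then there is a countable family $v_j\in M$ with $\sum_jv_jv_j^*=1$ and $u_g\alpha_g(v_j)=v_j$ for all $g\in\Lambda'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $Z$ for the center of $Q$, so that $Q'\cap M=Z$. Fix a nonzero projection $z_0\in Z$.

\begin{claim*}
The algebras $Qz_0$ and $\cF$ satisfy alternative (2) of Theorem~\ref{thm:popa}.
\end{claim*}

\begin{proof}[Proof of claim]
For $d\in\N$, let $N^\flat=(G^{\otimes\Z}\otimes\C^d)^{\otimes\Lambda}$, with the uniform trace on $\C^d$. It carries actions $\beta$, $\sigma$ and $\rho$ as before, where $\sigma$ and $\rho$ are trivial on the copies of $\C^d$. Repeat the construction of $M$ with $N\otimes N^\flat$ and the diagonal actions in place of $N$. This gives a tracial von Neumann algebra $\widetilde M\supseteq M$, to which $\alpha$ extends. We extend $\alpha'$ by the same formula as before.

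The closed spans of $(N^\flat)^\circ_\Sigma M$, for finite $\Sigma\subseteq\Lambda$, are $M$-bimodules, and $L^2(\widetilde M)$ is their direct sum. So $\alpha'$ permutes them, and Lemma~\ref{lem:gap} gives
\begin{equation}\label{eq:gap}
\delta\|x-E_M(x)\|_2\leq\max_{g\in S}\|\alpha'_g(x)-x\|_2\qquad(x\in\widetilde M).
\end{equation}

The factor of $N\otimes N^\flat$ at $h\in\Lambda$ is a direct sum of $d$ copies of $G^{\otimes\Z}\otimes G^{\otimes\Z}$. Let $\zeta_i$ be the automorphism that applies the flip to the $i$-th copy, for all $h$ at once. It commutes with $\beta$, $\sigma$ and $\rho$. Hence it extends to a trace-preserving automorphism of $\widetilde M$ that fixes $\cF$ and commutes with $\alpha$. On $\cH_\Sigma$, the map $E_M\circ\zeta_i$ is multiplication by $(1-1/d)^{|\Sigma|}$. For $b\in M$, we get
\begin{equation}\label{eq:trans}
\|\zeta_i(b)-b\|_2^2=2\sum_\Sigma\big(1-(1-1/d)^{|\Sigma|}\big)\|b_\Sigma\|_2^2\leq2\|\zeta_i(b)-E_M(\zeta_i(b))\|_2^2 .
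\end{equation}

Let $b\in Q$ be a unitary. Then $\zeta_i(b)=\zeta_i(u_g)\alpha_g(\zeta_i(b))\zeta_i(u_g)^*$, so
\[
\|\alpha'_g(\zeta_i(b))-\zeta_i(b)\|_2\leq2\|\zeta_i(u_g)-u_g\|_2 .
\]
The right side tends to zero as $d\to\infty$, by the equality in \eqref{eq:trans}. Fix $\varepsilon>0$ with $\varepsilon^2<\tau(z_0)$. Since $S$ and $\delta$ do not depend on $d$, we can use \eqref{eq:gap} and \eqref{eq:trans} to fix $d$ such that $\|\zeta_i(b)-b\|_2\leq\varepsilon$ for all $i$ and all unitaries $b\in Q$.

For an automorphism $\zeta$ of $\widetilde M$ commuting with $\alpha$, put
\[
I(\zeta)=\{x\in\widetilde M:bx=x\zeta(b)\text{ for all }b\in Q\}.
\]
Let $z(\zeta)$ be the join of the left supports of the elements of $I(\zeta)$. These supports commute with $Q$. The set $I(\zeta)$ is invariant under $x\mapsto u_g\alpha_g(x)\zeta(u_g)^*$, so $z(\zeta)$ is $\alpha'$-invariant. By \eqref{eq:gap} it lies in $M$, and thus in $Z$. If $x\in I(\zeta)$ and $y\in I(\zeta')$, then $x\zeta(y)\in I(\zeta\zeta')$. The join over $y$ of the left supports of these products is the left support of $x\zeta(z(\zeta'))=z(\zeta')x$. Therefore
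\[
z(\zeta\zeta')\geq z(\zeta)z(\zeta').
\]

The element of least $2$-norm in the closed convex hull of $\{b\zeta_i(b)^*:b\in Q\text{ unitary}\}$ belongs to $I(\zeta_i)$ and lies within $\varepsilon$ of $1$. So $\tau(z(\zeta_i))\geq1-\varepsilon^2$. Permutations of $\C^d$ induce automorphisms of $\widetilde M$ that fix $M$ pointwise and permute the $\zeta_i$ by conjugation. Hence $z(\zeta_i)$ does not depend on $i$. For $\zeta=\zeta_1\cdots\zeta_d$, it follows that $\tau(z(\zeta))\geq1-\varepsilon^2$. Thus there is a nonzero $x\in I(\zeta)$ with $z_0x=x$.

Let $M^\flat\subseteq\widetilde M$ be generated by $N^\flat$ and $\cF$. As $\zeta$ is the full flip, $\zeta(M)\subseteq M^\flat$. For every unitary $b\in Qz_0$, we obtain
\[
\|E_{M^\flat}(x^*bx)\|_2=\|E_{M^\flat}(x^*x)\zeta(b)\|_2=\|E_{M^\flat}(x^*x)\|_2>0 .
\]
Suppose that unitaries $b_j\in Qz_0$ satisfied alternative (1). The expectation $E_{M^\flat}$ restricts to $E_\cF$ on $M$. So for $n,n'\in N$ and $m,m'\in M^\flat$ we would have
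\[
E_{M^\flat}((nm)^*b_jn'm')=m^*E_\cF(n^*b_jn')m'\to0
\]
in $2$-norm. The products $nm$ span a dense subspace of $L^2(\widetilde M)$, so $\|E_{M^\flat}(x^*b_jx)\|_2\to0$. This is a contradiction.
\end{proof}

\begin{claim*}
There are a nonzero projection $z\in Zz_0$, a row $v\in M_{1,n}(M)$ with $vv^*=z$, and unitaries $c_g\in Zz$, such that $u_g\alpha_g(v)=c_gv$ for all $g\in\Lambda$.
\end{claim*}

\begin{proof}[Proof of claim]
Take $\varphi\colon Qz_0\to pM_n(\cF)p$ from the previous claim, and put
\[
I=\{v\in z_0M_{1,n}(M)p:bv=v\varphi(b)\text{ for all }b\in Qz_0\}\neq0 .
\]
This is a left $Z$-module with $II^*\subseteq Q'\cap M=Z$. It contains the polar parts of its elements, and it is invariant under $v\mapsto u_g\alpha_g(v)$.

Write $\Tr$ for the unnormalized trace on $M_n(M)$. By the Radon--Nikodym theorem, there are a projection $z_1\in Zz_0$ with $z_1I\neq0$ and a constant $k_0$ such that $\Tr(\varphi(z))\leq k_0\tau(z)$ for all projections $z\in Zz_1$. Consider nonzero projections $z\in Zz_1$ together with $v_1,\dots,v_k\in I$ satisfying $v_iv_j^*=\delta_{ij}z$. Such families exist for $k=1$. The $v_i^*v_i$ are orthogonal subprojections of $\varphi(z)$ of trace $\tau(z)$, so $k\leq k_0$. Choose a family with $k$ maximal. Then every $v\in zI$ equals $\sum_i(vv_i^*)v_i$, since otherwise the polar part of the difference would give a longer family over a smaller projection.

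Put $v=v_1$ and $r=v^*v$. We can write $u_g\alpha_g(v)=\sum_ic_{g,i}v_i$ with contractions $c_{g,i}\in Zz$. Hence
\[
\alpha_g(r)=\sum_{i,j}v_i^*v_j\,\varphi(c_{g,i}^*c_{g,j}).
\]
Let $\Sigma\neq\emptyset$. Take components in the $M_n(\cF)$-bimodules $M_n(\cH_\Sigma)$ and $M_n(\cH_{g\Sigma})$. We find
\[
\|r_\Sigma\|_2=\|\alpha_g(r)_{g\Sigma}\|_2\leq\sum_{i,j}\|(v_i^*v_j)_{g\Sigma}\|_2 ,
\]
and the right side tends to zero as $g\to\infty$. Thus $r\in M_n(\cF)$, so $\alpha_g(r)=r$. The row $u_g\alpha_g(v)$ then has the same left and right supports as $v$. It therefore equals $c_gv$, where $c_g=u_g\alpha_g(v)v^*$ is a unitary in $Zz$.
\end{proof}

Since $M$ is a factor, $u_g\alpha_g(u_h)=\nu(g,h)u_{gh}$ for some scalars $\nu(g,h)$. The last claim gives $c_gc_h=\nu(g,h)c_{gh}$. Applying a character of the abelian C*-algebra $Zz$, we see that $\nu$ is a coboundary. This proves (1).

If $\nu=1$, then $c$ is a homomorphism into an abelian group, so $c_g=z$ for $g\in\Lambda'$. The entries $v'$ of $v$ then satisfy $u_g\alpha_g(v')=v'$ for $g\in\Lambda'$. As $z_0$ was arbitrary, a maximal orthogonal family of projections $z$ obtained in this way has sum $1$. The entries of the corresponding rows are as required in (2).
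\end{proof}

\subsection{Distinguishing the actions}

\begin{theorem}\label{thm:tracial}
Let $A$ be a separable $\JS$-stable C*-algebra with a nontrivial lower semicontinuous trace, and let $X_1,X_2\in\cX$. The actions $\alpha^{X_i}\otimes\id_A$ are strongly outer. If they are outer conjugate, then $X_1$ and $X_2$ are homeomorphic.
\end{theorem}

\begin{proof}
Let $g\neq1$. By Lemma~\ref{lem:commutant}, $\alpha^X_g$ is outer on the factor $\overline{B_X}$. Hence $\alpha^X_g\otimes\id$ is outer on $\overline{B_X}\ovt R$ for every nonzero von Neumann algebra $R$: a suitable slice of an implementing unitary would be a nonzero multiple of a unitary implementing $\alpha^X_g$. Every trace on $B_X\otimes A$ is a product trace, so strong outerness follows.

Use the outer conjugacy to identify $B_{X_1}\otimes A$ with $B_{X_2}\otimes A$. Take the tensor product of the GNS representation of $B_{X_1}$ with a traceable factor representation of $A$ on a separable Hilbert space. This is a traceable factor representation. Let $\cA$ be its image, and let $M=\cA''$, with semifinite trace $\Tr$. By Lemma~\ref{lem:traceable}, for $i=1,2$ we have
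\[
\cA=B_{X_i}\otimes A_i\quad\text{and}\quad M=\overline{B_{X_i}}\ovt R_i,
\]
where $R_i=A_i''$ is a factor of type II. The actions $\alpha^i=\alpha^{X_i}\otimes\id$ preserve $\Tr$. There are unitaries $u_g\in\cM(\cA)\subseteq M$ with $\alpha^1_g=\Ad(u_g)\circ\alpha^2_g$.

\begin{claim*}
The two conclusions of Proposition~\ref{prop:rigid} hold for $u$ and $\alpha^2$.
\end{claim*}

\begin{proof}[Proof of claim]
Choose nonzero finite projections $f_i\in R_i$ with the same trace, and a unitary $y\in M$ with $yf_1y^*=f_2$. The unitaries $u'_g=yu_g\alpha^2_g(y^*)$ commute with $f_2$ and have the same scalar $2$-cocycle as $u$. On $f_2Mf_2=\overline{B_{X_2}}\ovt f_2R_2f_2$, the action $\Ad(u'_gf_2)\circ\alpha^2_g$ is conjugate to the restriction of $\alpha^1$ to $\overline{B_{X_1}}\ovt f_1R_1f_1$. By Lemma~\ref{lem:commutant}, Proposition~\ref{prop:rigid} applies to it. This gives the first conclusion.

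When $u$ is a cocycle, it also gives $v_j'\in f_2Mf_2$ with $\sum_jv'_jv_j'^*=f_2$ and $u'_g\alpha^2_g(v'_j)=v'_j$ for $g\in\Lambda'$. Choose $r_k\in R_1$ with $\sum_kr_kf_1r_k^*=1$. Since $u_g\alpha^2_g(r_k)=r_ku_g$, the elements $r_ky^*v'_j$ are as required.
\end{proof}

We may thus assume that $u$ is a cocycle, and we take $v_j$ as in the claim. Let $\kappa^i$ be the Koopman representation of $\alpha^i$ on $L^2(M,\Tr)$, and let $\cA$ act by left multiplication. The map $\xi\mapsto(\xi v_j)_j$ is an isometry into a direct sum of copies of $L^2(M,\Tr)$, and it intertwines the left actions of $\cA$. For $g\in\Lambda'$,
\[
\kappa^1_g(\xi)v_j=u_g\alpha^2_g(\xi)u_g^*v_j=u_g\alpha^2_g(\xi)\alpha^2_g(v_j)=u_g\kappa^2_g(\xi v_j).
\]
Hence $\|\sum a_g\kappa^1_g\|\leq\|\sum a_gu_g\kappa^2_g\|$ for all finite sums over $g\in\Lambda'$ with $a_g\in\cA$. Now exchange the roles of the two actions, using the cocycle $u^*$ for $\alpha^1$. This gives the reverse inequality. Let $C_i$ be the closed span of $\cA\kappa^i(\Lambda')$. We have obtained an isomorphism $C_1\to C_2$ that is the identity on $\cA$.

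Let $e_i$ be the projection onto $L^2(P_{X_i}\otimes G)\otimes L^2(R_i)$. By \eqref{eq:decomp} and Lemma~\ref{lem:gap}, it belongs to $C^*(\kappa^i(\Lambda'))\subseteq\cM(C_i)$. We have $\kappa^i_ge_i=e_i$, and $e_iae_i=(E\otimes\id)(a)e_i$ for $a\in\cA$. The algebra $P_{X_i}\otimes G\otimes A_i$ acts faithfully on the range of $e_i$. So $e_i$ has type $X_i$.

Use the isomorphism to regard $e_1$ as a nonzero multiplier of $C_2$. Since $C_2e_2L^2(M,\Tr)$ spans a dense subspace of $L^2(M,\Tr)$, we have $e_1C_2e_2\neq0$. Proposition~\ref{prop:corner} finishes the proof.
\end{proof}

\section{Actions on \texorpdfstring{$\Oi$}{O-infinity}-stable algebras}\label{sec:Oinf}

Without traces there is no preferred Koopman representation. We use a different model, and we consider all of its invariant irreducible representations at once.

Let $P_X$ act on the second factor of $\mathcal K=\ell^2(\Lambda)\otimes\cH_\Omega$. Let $\cT_X$ be the universal unital C*-algebra generated by a unital copy of $P_X$ and elements $s(\xi)$, depending linearly on $\xi\in\mathcal K$, subject to
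\[
s(\eta)^*s(\xi)=\langle\xi,\eta\rangle1\quad\text{and}\quad ps(\xi)=s(p\xi)\qquad(p\in P_X).
\]
This is the Toeplitz--Pimsner algebra of the correspondence $\mathcal K\otimes P_X$. The representation of $P_X$ on $\mathcal K$ is faithful and contains no nonzero compact operator. In this situation, $\cT_X$ is simple, purely infinite and nuclear, and $P_X\to\cT_X$ is a KK-equivalence \cite{Kum,Pim}. So $\cT_X\cong\Oi$ by Theorem~\ref{thm:known}(2).

The words $s(\xi_1)\cdots s(\xi_m)\,p\,s(\eta_n)^*\cdots s(\eta_1)^*$ span a dense subspace of $\cT_X$. The vacuum expectation $E\colon\cT_X\to P_X$ annihilates those with $m+n>0$.

\begin{definition}
We let $\vartheta^X$ be the action of $\Lambda$ on $\cT_X$ that fixes $P_X$ and satisfies $\vartheta^X_g(s(\xi))=s(g\xi)$. Here $\Lambda$ acts on $\mathcal K$ through the left regular representation.
\end{definition}

By Theorem~\ref{thm:PX}(3), the conjugacy class of $\vartheta^X$ depends only on the homeomorphism type of $X$.

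Let $A$ be a nonzero separable C*-algebra, and put $\cA=\cT_X\otimes A$. Call an irreducible representation $\pi$ of $\cA$ \emph{invariant} if every $\vartheta^X_g\otimes\id_A$ is implemented by a unitary $U^\pi_g$. These unitaries are unique up to scalars. We extend $\pi$ to $\cM(\cA)\supseteq\cT_X$. For $h\in\Lambda$, let $p_h$ be the projection onto the closed span of the ranges of $\pi(s(\xi))$, for $\xi\in\delta_h\otimes\cH_\Omega$. These projections are orthogonal and commute with $\pi(P_X\otimes A)$, and $U^\pi_gp_h(U^\pi_g)^*=p_{gh}$. Put $e_\pi=1-\sum_hp_h$. Then
\begin{equation}\label{eq:vac}
e_\pi\pi(a)e_\pi=\pi((E\otimes\id)(a))e_\pi\qquad(a\in\cA).
\end{equation}

\begin{lemma}\label{lem:vacuum}
For every invariant irreducible representation $\pi$, the projection $e_\pi$ is nonzero, and each $U^\pi_g$ acts as a scalar on its range. Moreover, every irreducible representation of $P_X\otimes A$ occurs on the range of some $e_\pi$.
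\end{lemma}

\begin{proof}
Suppose that $e_\pi=0$. Let $(\xi_i)$ be an orthonormal basis of $\mathcal K$, and set $\Theta(y)=\sum_i\pi(s(\xi_i))y\pi(s(\xi_i))^*$ for bounded operators $y$. Then $\Theta$ is a unital endomorphism, characterized by
\[
\Theta(y)\pi(s(\xi))=\pi(s(\xi))y\qquad(\xi\in\mathcal K).
\]
It follows that $\Theta$ commutes with $\Ad(U^\pi_g)$, that its range commutes with $\pi(P_X)$, and that it preserves the commutant of $\pi(1\otimes A)$. For $f\in\ell^\infty(\Lambda)$, set
\[
\Phi_m(f)=\frac1m\sum_{n=1}^m\Theta^n\Big(\sum_hf(h)p_h\Big).
\]
The maps $\Phi_m$ are unital and positive, and they intertwine translation by $g$ with $\Ad(U^\pi_g)$. Their ranges commute with $\pi(P_X\otimes A)$, and $\|[\Phi_m(f),\pi(s(\xi))]\|\leq2\|f\|\|\xi\|/m$. A pointwise weak limit point of $(\Phi_m)$ thus takes values in $\pi(\cA)'=\C$. It is an invariant mean on $\Lambda$, which is a contradiction.

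By \eqref{eq:vac}, the algebra $P_X\otimes A$ acts irreducibly on the range of $e_\pi$. The unitary $U^\pi_g$ commutes with $e_\pi$ and with $\pi(P_X\otimes A)$, so it is a scalar there.

Finally, let $\varphi$ be a pure state of $P_X\otimes A$, and let $\pi$ be the GNS representation of the $\Lambda$-invariant state $\varphi\circ(E\otimes\id)$. Define $e_\pi\in\pi(\cA)''$ as above. Its range contains the cyclic vector, and by \eqref{eq:vac} it carries the GNS representation of $\varphi$. Every element of $\pi(\cA)'$ is therefore a scalar on this range, and hence a scalar. So $\pi$ is irreducible and invariant.
\end{proof}

\begin{theorem}\label{thm:infinite}
Let $A$ be a nonzero separable C*-algebra, and let $X_1,X_2\in\cX$. The actions $\vartheta^{X_i}\otimes\id_A$ are strongly outer. If they are outer conjugate, then $X_1$ and $X_2$ are homeomorphic.
\end{theorem}

\begin{proof}
The algebra $\cT_X\otimes A$ has no traces, so only outerness has to be checked. Suppose that $\vartheta^X_g\otimes\id_A$ is inner, with $g\neq1$. Slicing gives a nonzero $y\in\cT_X$ with $yb=\vartheta^X_g(b)y$ for all $b\in\cT_X$. Let $(\xi_n)$ be an orthonormal sequence in $\delta_1\otimes\cH_\Omega$. Then $s(g\xi_n)^*ys(\xi_n)=y$ for all $n$. However, $s(g\xi_n)^*bs(\xi_n)\to0$ for every word $b$, and hence for every $b\in\cT_X$. This is a contradiction.

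Fix $X$ and write $\cA=\cT_X\otimes A$. Take the direct sum of a set of representatives of the invariant irreducible representations, and put $U_g=\bigoplus_\pi U^\pi_g$ and $e=\bigoplus_\pi e_\pi$. By Lemma~\ref{lem:vacuum}, $P_X\otimes A$ acts faithfully on the range of $e$. Since $\cT_X$ is simple and nuclear, $\cA$ acts faithfully too.

Let $\Gamma$ be the group generated by the commutators $U_gU_hU_g^*U_h^*$. It does not depend on the scalars in the choice of the $U^\pi_g$. Let $C$ be the closed span of $\cA\Gamma$, which is a separable C*-algebra. By Lemma~\ref{lem:vacuum}, $\Gamma$ acts trivially on the range of $e$. For each $g\in\Lambda'$, some element of $\Gamma$ permutes the projections $p_h$ according to $g$. So $e\in C^*(\Gamma)\subseteq\cM(C)$ by Lemma~\ref{lem:gap}. By \eqref{eq:vac}, $e$ has type $X$.

Now perturb the action by unitaries $u_g\in\cM(\cA)$. The invariant irreducible representations stay the same, and $U_g$ is replaced by $u_gU_g$. Each commutator is thereby multiplied by a unitary of $\cM(\cA)$, so $C$ does not change. An outer conjugacy therefore produces two projections $e_1,e_2\in\cM(C)$, of types $X_1$ and $X_2$. By Lemma~\ref{lem:vacuum}, both are nonzero in each irreducible summand $\pi$. Hence $e_1\cA e_2\neq0$, and Proposition~\ref{prop:corner} applies.
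\end{proof}

\section{Conjugacy, cocycle conjugacy, and weak cocycle conjugacy are complete}\label{sec:borel}

\subsection{Borel complexity of equivalence relations}

Let $\mathsf E$ and $\mathsf F$ be equivalence relations on standard Borel spaces. A \emph{Borel reduction} of $\mathsf E$ to $\mathsf F$ is a Borel map $f$ such that $x\mathrel{\mathsf E}y$ if and only if $f(x)\mathrel{\mathsf F}f(y)$. Among the orbit equivalence relations of Borel actions of Polish groups, there is one to which all the others are Borel reducible \cite[Chapter 5]{Gao}. It is called the \emph{complete orbit equivalence relation}. It is a complete analytic set, since isomorphism of countable graphs reduces to it \cite{FS}. It is not classifiable by countable structures \cite{Hjo}. By \cite{Zie}, it is Borel bireducible with the relation of homeomorphism on $\cX$.

\subsection{Parametrizing actions}

For a separable C*-algebra $A$, the set $\Act_\Lambda(A)$ of actions is a closed subset of the Polish space $\Aut(A)^\Lambda$.

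\begin{lemma}\label{lem:upper}
Conjugacy, cocycle conjugacy, and weak cocycle conjugacy on $\Act_\Lambda(A)$ are Borel reducible to the complete orbit equivalence relation.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the unitary group of $\cM(A)$, which is Polish in the strict topology. Consider pairs $(\alpha,o)\in\Aut(A)^\Lambda\times\mathcal U^{\Lambda\times\Lambda}$. The group $\Aut(A)$ acts on them by transport of structure, and $\T^{\Lambda\times\Lambda}$ acts by multiplying $o$. The group $\mathcal U^\Lambda$ acts by
\[
u\cdot(\alpha,o)=\big((\Ad(u_g)\circ\alpha_g)_g,\ (u_g\alpha_g(u_h)o(g,h)u_{gh}^*)_{g,h}\big).
\]
The map $\alpha\mapsto(\alpha,1)$ reduces the three relations to the orbit equivalence relations of $\Aut(A)$, of $\mathcal U^\Lambda\rtimes\Aut(A)$, and of $(\mathcal U^\Lambda\rtimes\Aut(A))\times\T^{\Lambda\times\Lambda}$, respectively.
\end{proof}

\begin{lemma}\label{lem:borel}
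There is a Borel map $\cX\to\Act_\Lambda(\JS)$ that sends $X$ to an action conjugate to $\alpha^X\otimes\id_\JS$. There is also a Borel map $\cX\to\Act_\Lambda(\Oi)$ that sends $X$ to an action conjugate to $\vartheta^X$.
\end{lemma}

\begin{proof}
Let $f$ run over a countable dense subset of $C_0((0,1]\times K)$, and let $e_{ij}$ be the matrix units of $M_4$. Then $S_X$ is generated by $1$ and the following functions:
\begin{itemize}
\item $fe_{ii}$, for all $i$;
\item $f\cdot\operatorname{dist}(\cdot,[0,\frac12]\times X)\,e_{ij}$, for $e_{ij}\in M_2\oplus M_2$;
\item $f\cdot\operatorname{dist}(\cdot,[0,1]\times X)\,e_{ij}$, for all $i,j$.
\end{itemize}
These generators depend continuously on $X$. Hence $P_X\subseteq P_*$ also has countably many generators that depend continuously on $X$.

Let $D_X$ denote either $B_X\otimes\JS$ or $\cT_X$, and let $D$ denote $\JS$ or $\Oi$ accordingly. Each $D_X$ is a subalgebra of the separable algebra $D_*$ built in the same way from $P_*$. Adding generators that do not depend on $X$, we obtain a countable $\Lambda$-set $J$ and continuous maps $d_j\colon\cX\to D_*$, for $j\in J$. The $d_j(X)$ generate $D_X$, and $g\in\Lambda$ sends $d_j(X)$ to $d_{gj}(X)$.

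Let $\mathcal Y\subseteq\cX\times D^J$ consist of the pairs $(X,b)$ such that $d_j(X)\mapsto b_j$ extends to an isomorphism $D_X\to D$. This means that the $b_j$ generate $D$, and that all $*$-polynomials over $\mathbb Q(i)$ have the same norm at $b$ and at $d(X)$. So $\mathcal Y$ is Borel. Each section $\mathcal Y_X$ is a single orbit of $\Aut(D)$.

Call $W\subseteq D^J$ \emph{$X$-small} if $\{\psi\in\Aut(D):\psi(b)\in W\}$ is meager for some, equivalently every, $b\in\mathcal Y_X$. The $X$-small sets form a $\sigma$-ideal that does not contain $\mathcal Y_X$. For a Borel family of sets $W$, being $X$-small is both an analytic and a coanalytic condition by \cite[Theorem 16.1]{Kec}, so it is Borel. The large section uniformization theorem \cite[Theorem 18.6]{Kec} now gives a Borel map $X\mapsto b(X)\in\mathcal Y_X$. The action on $D$ in which $g$ sends $b_j(X)$ to $b_{gj}(X)$ is conjugate to the given one. As a function of $X$ it has a Borel graph, so it is Borel.
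\end{proof}

\subsection{Reducing spaces to actions}

\begin{theorem}\label{thm:reduction}
Let $\Lambda$ and $A$ be as in Theorem~\ref{thm:main}. There is a Borel map $X\mapsto\alpha^{X,A}$ from $\cX$ to $\Act_\Lambda(A)$, taking values in the strongly outer actions, such that the following are equivalent for $X,Y\in\cX$:
\begin{enumerate}
\item $X$ and $Y$ are homeomorphic;
\item $\alpha^{X,A}$ and $\alpha^{Y,A}$ are conjugate;
\item $\alpha^{X,A}$ and $\alpha^{Y,A}$ are cocycle conjugate;
\item $\alpha^{X,A}$ and $\alpha^{Y,A}$ are weakly cocycle conjugate;
\item $\alpha^{X,A}$ and $\alpha^{Y,A}$ are outer conjugate.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:known}(3), either $A$ has a nontrivial lower semicontinuous trace or $A$ is $\Oi$-stable. Put $D=\JS$ in the first case and $D=\Oi$ in the second, and fix an isomorphism $D\otimes A\cong A$. Tensor the actions on $D$ from Lemma~\ref{lem:borel} with $\id_A$. This gives a Borel map $X\mapsto\alpha^{X,A}$, where $\alpha^{X,A}$ is conjugate to $\alpha^X\otimes\id_A$ or to $\vartheta^X\otimes\id_A$, respectively.

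The implication (1)$\Rightarrow$(2) follows from Theorem~\ref{thm:PX}(3), and (2)$\Rightarrow$(3)$\Rightarrow$(4)$\Rightarrow$(5) is immediate. Strong outerness and (5)$\Rightarrow$(1) are the content of Theorems~\ref{thm:tracial} and~\ref{thm:infinite}.
\end{proof}

Together with Lemma~\ref{lem:upper} and Zielinski's theorem, this yields Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:complete}
Let $\Lambda$ and $A$ be as in Theorem~\ref{thm:main}. Conjugacy, cocycle conjugacy, and weak cocycle conjugacy of strongly outer actions of $\Lambda$ on $A$ are Borel bireducible with the complete orbit equivalence relation.
\end{corollary}

We state the strongly self-absorbing case separately, for comparison with \cite{GL1,GL2}. It contains part~(2) of Conjecture~\ref{cnj}.

\begin{corollary}
Let $D$ be a strongly self-absorbing C*-algebra, and let $\Lambda$ be any countable nonamenable group. Then $\Lambda$ has continuum many strongly outer actions on $D$, no two of which are outer conjugate. Cocycle conjugacy of strongly outer actions of $\Lambda$ on $D$ is a complete orbit equivalence relation, and hence a complete analytic set.
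\end{corollary}

\end{document}
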